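# Unique continuation at cylindrical singularities and finiteness of singular times in mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a neck singularity of mean curvature flow in $\mathbb R^{n+1}$ is either isolated in spacetime or lies on a real-analytic curve along which the flow vanishes at a single time. Consequently the flow of every closed mean-convex surface in $\mathbb R^3$, every embedded sphere in $\mathbb R^3$, and every closed two-convex hypersurface has finitely many singular times, and all its limit flows are selfsimilar. No symmetry or genericity is assumed. These results follow from a unique continuation theorem valid at every cylindrical singularity: either the flow collapses onto a real-analytic submanifold of full dimension, or the singularity has finite order and a polynomial profile.

## 1. Introduction

A *flow* is an $n$-dimensional unit-regular, cyclic, integral Brakke flow in $\mathbb R^{n+1}$, $n\ge2$, with bounded area ratios. We write $M_t$ for the time-slices of its spacetime support and $\mathcal S$ for its singular set. A point has *type $k$* if some tangent flow there is a multiplicity-one cylinder $\mathbb R^k\times S^m(\sqrt{-2mt})$, where $m=n-k$. Points of type 0 are *spherical* singularities and points of type 1 are *neck* singularities. Dimension means parabolic Hausdorff dimension.

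The ancient flows that can model a cylindrical singularity are now classified. This was done for necks in [CHH, CHHW]. The general problem was organized by the quantization theorem of Du and Haslhofer [DH] and solved by Bamler and Lai [BL].

The classification does not say whether singularities can accumulate. It has long been expected that a mean-convex surface has only finitely many singular times. Colding and Minicozzi conjectured that $\mathcal S$ has finitely many components when all singularities are spherical or cylindrical [CM16, Conjecture 1.6]. Ilmanen and White conjectured that limit flows are selfsimilar [Il03, Wh03]. For mean-convex surfaces this is equivalent to finiteness of the number of spherical singularities [BCHH].

The best previous results are the following.

- For mean-convex flows, $\dim\mathcal S\le n-1$ [Wh00]. Up to lower-dimensional sets, $\mathcal S$ is contained in Lipschitz submanifolds [CM16], and even in $C^{2,\alpha}$ submanifolds [SWX2]. In $\mathbb R^3$ and $\mathbb R^4$ almost every time is regular [CM16].
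- Finiteness holds for rotated graphs [AAG].
- Nondegenerate cylindrical singularities are isolated [SX1, SWX1]. Building on [Sz], Daniels-Holgate, Hershkovits and Székelyhidi [DHS] proved that *generic* surfaces, and generic mean-convex hypersurfaces, develop finitely many singularities. For a given flow, a finiteness result conditional on hypotheses about $\mathcal S$ appears in [Ze].
- A rescaled flow that is a global small graph over a cylinder and converges superexponentially is the cylinder. This fails for local graphs [HZ].

### 1.1 Results

**Theorem A.** *Let $X$ be a neck singularity of a flow. Then either $X$ is an isolated point of $\mathcal S$, or near $X$ the set $\mathcal S$ is a real-analytic curve in one time-slice. In the second case the flow near $X$ collapses onto this curve and is empty afterwards.*

**Theorem B.** *Suppose a flow starts from a smooth closed embedded hypersurface and has only spherical and neck singularities.*

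1. *The set $\mathcal S$ consists of finitely many points and finitely many closed embedded real-analytic curves. Each curve lies in one time-slice, and a component of the flow collapses onto it. In particular, there are finitely many singular times.*
2. *Every nonempty limit flow is a plane, a round shrinking sphere, a round shrinking cylinder or a translating bowl. Ancient ovals do not occur.*

The hypothesis holds for all mean-convex surfaces in $\mathbb R^3$ and all two-convex hypersurfaces [Wh03, Wh15, HK]. It also holds for all embedded spheres in $\mathbb R^3$ [Bre, BK]. Thus the conjectures above hold in these cases. Moreover, a curve that is smooth but not analytic is never the singular set of such a flow. This disproves a conjecture recorded in [SX2] and gives a necessary condition in [Ha, Problem 5.6].

Theorem A is the case $k=1$ of the next result. Write points as $(x,y)\in\mathbb R^k\times\mathbb R^{m+1}$, and let $\partial$ denote derivatives in $x$.

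**Theorem C.** *Let the spacetime origin have type $k\geq1$, with axis $\mathbb R^k\times\{0\}$. Exactly one of the following holds.*

**(I)** *Near the origin, $\mathcal S=\{(x,c_\infty(x),0)\}$ for a real-analytic map $c_\infty$, and all these points have type $k$. Near the origin the flow collapses onto this set at time $0$ and is empty for $t>0$.*

**(II)** *There are an integer $d\ge2$, a compact set $\mathcal P$ of nonzero homogeneous polynomials of degree $d$ on $\mathbb R^k$, and radii $R(t)\to0$ with $R(t)/\sqrt{|t|}\to\infty$ as $t\nearrow0$, with the following properties.*

- *(a) There are $P_t\in\mathcal P$ such that, uniformly for $|z|\le1$, the cross-section of $M_t$ near the origin over $x=R(t)z$ is $o(\sqrt{|t|})$-close to a round sphere of radius $\sqrt{2m|t|(1+P_t(z))}$.*
- *(b) Every Hausdorff limit of parabolic blowups of $\mathcal S$ at the origin lies in $\{(x,0,0):\partial P(x)=0\}$ for some $P\in\mathcal P$.*

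*If $d\ge3$, one can take $\mathcal P$ to be a single polynomial and $R(t)$ a multiple of $|t|^{1/d}$.*

Neckpinches with the profiles in (II)(a) were constructed in [AV]. Analogous profiles for the semilinear heat equation were classified in [Ve].

**Theorem D.** *In any flow, the points of type $k$ satisfying (II) form a set of dimension at most $k-1$. Suppose a flow starts from a smooth closed embedded hypersurface and has only spherical and cylindrical singularities, as is the case for mean-convex flows. Then $\mathcal S$ is the disjoint union of finitely many closed real-analytic $(n-1)$-manifolds, each in one time-slice, and a compact set of dimension at most $n-2$.*

We do not prove finiteness of singular times in the presence of singularities of type $k\ge2$.

### 1.2 Method

Tsiamis [Ts] showed that for suitable smooth ambient metrics, arbitrarily close to the Euclidean one, any closed subset of the axis can be the singular set. So a proof must use the analyticity of the equation.

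We complexify the axial variable $x$. At time $-\ell^2$, the extinction time of the cylinder that best fits the flow over $x$ is a holomorphic function $\ell^2f(x)$. Where $f$ is small, this function is almost independent of time. We follow the radius on which $f$ remains small, measured in a weighted norm of its Taylor series. The part of this norm carried by low degrees is almost monotone (Lemma 3.3).

If the radius ever drops quickly, low degrees dominate forever, and this gives (II). If it never does, we propagate that information along a chain of balls. The tube then survives until time $0$ over a ball of fixed size, and this gives (I).

Several tools are borrowed. Holomorphic extensions come from the parameter trick, as in [An]. Discrete renormalization was applied to blowup problems in [BrK]. Lemma 3.3 is in the spirit of the Merle–Zaag lemma [MZ] and of classical doubling-index arguments.

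### 1.3 Results used

**(E1)** We use compactness, monotonicity, local regularity, avoidance of spheres and pseudolocality for Brakke flows [Bra, Il94, Wh05, INS]. In particular, convergence is smooth where the limit is smooth with multiplicity one, and a limit of singular points is singular. A flow starting from a round cylinder of multiplicity one is the shrinking cylinder.

**(E2)** Cylindrical tangent flows are unique, also at $-\infty$ [CM15].

**(E3)** A smooth complete embedded self-shrinker with $H>0$ and bounded area ratios is a round sphere or cylinder [Hu93, CM12].

**(E4)** Suppose an ancient flow has tangent flow $\mathbb R^k\times S^m$ at $-\infty$, with multiplicity one. Then it is a round shrinking cylinder, or it is $\mathbb R^{k-1}\times$bowl, or it bends inwards quadratically. The last case means that, after a rotation, the graph function $\phi$ of $e^{\tau/2}M_{-e^{-\tau}}$ over the cylinder satisfies
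$$|\tau|\,\phi\to-\tfrac{\sqrt{2m}}4\sum_{i\le r}(x_i^2-2)\quad\text{in }C^2_{\rm loc}\text{ as }\tau\to-\infty,\quad\text{for some }r\ge1.$$
For $k=1$ see [CHH, CHHW, ADS]. In general the flow is noncollapsed by [BL]. The statement is then the quantization theorem together with the rank-zero classification, proved in $\mathbb R^4$ in [DH] and in all dimensions in [DZ].

**(E5)** For the closed flows in Theorem D, the set of points of type $n-1$ is compact. Near each of its points it is a Lipschitz graph, for the parabolic metric, over a subset of the axis [CM16]. This is used only for Theorem D.

Constants depend only on $n$ and the area ratio bound, unless stated otherwise. They are chosen in the order $\lambda,\kappa,\varepsilon_0,D,\varepsilon_1,\varepsilon,N_0,\sigma,C_*$.

## 2. One step of the flow in the complex domain

### 2.1 Tubes

Let $S\subset\mathbb R^{m+1}$ be the unit sphere, with covariant derivative $\nabla$. Consider a hypersurface whose cross-section over each $x$ is strictly convex, with support function $h(x,\omega)$, $\omega\in S$. It is parametrized by $(x,h\omega+\nabla h)$. Its outward normal is $(-\partial h,\omega)/W$, where $W^2=1+\sum h_i^2$ and $h_i=\partial_ih$.

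Put $b=\nabla^2h+hg_S$ and $\xi=b\,d\omega+\sum\nabla h_i\,dx_i$. The induced metric is $|dx|^2+(\partial h\cdot dx)^2+|\xi|^2$, and the second fundamental form satisfies
$$W\cdot\mathrm{II}=-\sum h_{ij}\,dx_idx_j+b(d\omega,d\omega).\tag{2.1}$$
The normal speed is $h_t/W$. Expressing $d\omega$ through $\xi$ and $dx$ and taking the trace, we see that mean curvature flow reads
$$h_t=\sum_{i,j}\Big(\delta_{ij}-\frac{h_ih_j}{W^2}\Big)\big(h_{ij}-b^{-1}(\nabla h_i,\nabla h_j)\big)-\operatorname{tr}b^{-1}.\tag{2.2}$$
The round cylinder with axis $y=\sum x_ip_i$ and extinction time $t_*$ is the solution
$$h=\sum x_i\,p_i\cdot\omega+\sqrt{2m(t_*-t)}\,E(p,\omega),\qquad E(p,\omega)=\Big(1+\sum(p_i\cdot\omega)^2\Big)^{1/2}.\tag{2.3}$$

Let $D$ be a large constant. We call $M_t$ an *$\ell$-tube with core $c$* over a ball $B\subset\mathbb R^k$ if its part in $\{x\in B,\ |y-c(x)|<D\ell\}$ has these properties:

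- It consists of regular points.
- The $i$-th covariant derivative of II is bounded by $\ell^{-1-i}$ for $0\le i\le3$.
- Its cross-section over each $x\in B$ is one closed strictly convex hypersurface. The support function $h$ is smooth, and its first spherical harmonic is $c(x)\cdot\omega$.

Fix $\alpha\in(0,1)$. Let $\mathcal W\subset C^{2,\alpha}(S;\mathbb C)$ consist of the functions orthogonal to constants and linear functions. Since $E$ is positive and even in $\omega$, there is a unique decomposition
$$h=c\cdot\omega+\ell\big(\sqrt{2m(1+f)}\,E(p,\omega)+w\big),\qquad p=\partial c,\quad f(x)\in\mathbb R,\quad w(x)\in\mathcal W.\tag{2.4}$$
We call $U=(f,w,p)$ the *state* of the tube. It is a function of $x$ with values in $\mathbb C\times\mathcal W\times(\mathbb C^{m+1})^k$, normed by $|U|=|f|+|w|+|p|$.

Suppose $M_{-1}$ is a 1-tube with core $c$, and put $v=h-c(x)\cdot\omega-\sqrt{-2mt}$ for $t\geq-1$. Then (2.2) takes the form
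$$v_t=G(v,\partial v,\partial^2v,p,\partial p),\qquad v|_{t=-1}=u(U):=\sqrt{2m(1+f)}\,E(p,\cdot)-\sqrt{2m}+w.\tag{2.5}$$
Here $G$ also depends on $(\omega,t)$ and involves $\nabla^2v$ and $\nabla\partial v$. Extend all products complex-bilinearly. Since $G$ is built from bounded linear maps, products and inverses, it defines holomorphic maps between complex Hölder spaces near $0$. We have $G(0)=0$, and the linearization in $v$ is
$$v_t=\Delta_xv+\frac{(\Delta_S+m)v}{2m|t|}.\tag{2.6}$$

For initial data $w\in\mathcal W$ independent of $x$, equation (2.6) gives $\lambda v|_{t=-\lambda^{-2}}=Tw$, where $T=\lambda^{2+\Delta_S/m}$. Since $-\Delta_S\ge2(m+1)$ on $\mathcal W$, we have $\|T\|\le C\lambda^{-2/m}$. Fix $\lambda\ge16$ with $\|T\|\le1/4$. Put $I=[-1,-\lambda^{-2}]$, and let $Z$ be the complex parabolic Hölder space $C^{2,\alpha}(S\times I)$.

### 2.2 Holomorphic continuation

Write $B(x,r)\subset\mathbb R^k$ and $\mathbb B(z,r)\subset\mathbb C^k$ for Euclidean balls. For a small constant $\kappa$, define the *lens*
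$$\Lambda(x_0,R)=\bigcup_{x\in B(x_0,R)}\mathbb B\big(x,\kappa(R-|x-x_0|)\big).$$
It is convex, and $\mathbb B(x_0,\kappa R)\subset\Lambda(x_0,R)\subset\mathbb B(x_0,R)$.

**Lemma 2.1.** *There is $\kappa\in(0,1/10)$ such that, for every $\varepsilon_0>0$, the following holds if $D$ is large and $\varepsilon_1$ is small. Let $M_{-1}$ be a 1-tube over $B(0,L)$, $L\geq4D$, whose state extends holomorphically to $\Lambda(0,L)$ with $|U|\le\varepsilon_1$. Put $\Omega=\{|x|<L-D,\ |y-c(x)|\le D/2\}$.*

- *(a) For $|t|\le1$ we have $M_t\cap\Omega\subset\{|y-c(x)|\le10n\}$.*
- *(b) For $t\in I$, the set $M_t\cap\Omega$ is regular, has $H>0$, and has strictly convex cross-sections.*
- *(c) $M_{-\lambda^{-2}}$ is an $\ell$-tube over $B(0,L-D)$ whenever $0.9\le\lambda\ell\le1.1$. Its core $c^+$ satisfies $|c^+-c|\le1$.*
- *(d) The function $v$ extends to a holomorphic map $\Lambda(0,L-2D)\to Z$, and $|v|+|\partial v|+|\partial^2v|+|\partial p|\le\varepsilon_0$ there.*

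*Proof.* We first prove (a)–(c) for any fixed $\kappa$. If $(x,y)\in\Omega$ and $|y-c(x)|>10n$, the ball of radius $3\sqrt n$ about $(x,y)$ misses $M_{-1}$. Avoidance gives (a).

Now take any sequence of such flows with $D\to\infty$ and $\varepsilon_1\to0$, and any points $x\in B(0,L-D)$. Translate $(x,c(x))$ to the origin. The curvature bounds in the definition of a tube give $C^4_{\rm loc}$ convergence of the initial slices to the standard cylinder. By pseudolocality and local regularity, the flows converge to the shrinking cylinder on $I$. The convergence is $C^4_{\rm loc}$ up to the initial time and smooth afterwards. Also $c\to0$ smoothly, by Cauchy's estimates for $p$. Together with (a), this proves (b) and (c). It also shows that the $C^{2,\alpha}$ norm of $v$ on $B(0,L-D)\times S\times I$ is at most any prescribed $\varepsilon'>0$.

For (d), consider the following problem on $\mathbb R^k\times S\times I$:
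$$V_t=G(V,\partial^aV,\partial^a\partial^aV,\pi,\pi')+g,\qquad V|_{t=-1}=V_0,\qquad\partial_i^a=\partial_i-\sum_la_{il}\partial_l.\tag{2.7}$$
Its complex-valued parameters are $a\in C^2(\mathbb R^k\times I)$, $\pi,\pi',g\in C^\alpha$ and $V_0\in C^{2,\alpha}$, with uniform norms. The linearization in $V$ at the origin is (2.6), which is invertible by Schauder theory. By the implicit function theorem, for small parameters there is a unique solution in a fixed small ball of $C^{2,\alpha}$, and it depends holomorphically on the parameters. It vanishes when $\pi,\pi',g,V_0$ vanish, so its norm is at most a constant times the sum of their norms. None of this depends on $L$ or $D$.

Choose a smooth function $\varphi$, with derivatives of orders one to three bounded by $C(n)$, such that
$$(L-D-5-|x|)_+\le\varphi(x)\le(L-D-3-|x|)_+.$$
Choose a cutoff $\chi$ equal to 1 on $B(0,L-D-2)$ and supported in $B(0,L-D-1)$. Then $\chi v$ solves (2.7) with $a=0$, $\pi=\chi p$, $\pi'=\chi\,\partial p$, and an error $g$. This error has norm at most $C(\varepsilon'+\varepsilon_1)$ and vanishes on $B(0,L-D-2)$.

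For small $\zeta\in\mathbb R^k$ let $\Theta_\zeta(x)=x+\varphi(x)\zeta$. Composition with $\Theta_\zeta$ leaves $g$ and $\chi$ unchanged. By the chain rule, $(\chi v)\circ\Theta_\zeta$ solves (2.7) with the same $g$ and with
$$a_{il}=\frac{\zeta_l\,\partial_i\varphi}{1+\zeta\cdot\partial\varphi},\qquad(\pi,\pi',V_0)=\chi\cdot\big(p,\partial p,u(U)\big)\circ\Theta_\zeta.$$
Since $\|a\|_{C^2}\le C(n)|\zeta|$, we can fix $\kappa$ so that $a$ is admissible in (2.7) for all $\zeta\in\mathbb B(0,2\kappa)$.

For $\zeta\in\mathbb B(0,\kappa)$ and $x\in\operatorname{supp}\chi$ we have $\mathbb B(\Theta_\zeta(x),\kappa D)\subset\Lambda(0,L)$. By Cauchy's estimates, $\pi,\pi',V_0$ are therefore holomorphic in $\zeta\in\mathbb B(0,\kappa)$, with norms at most $C\varepsilon_1$. So the solution $V_\zeta$ of (2.7) is holomorphic in $\zeta$, with norm at most $C(\varepsilon'+\varepsilon_1)$. For real $\zeta$ it equals $(\chi v)\circ\Theta_\zeta$, by uniqueness.

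Evaluating $V_\zeta$ at $x$ extends $v$ to $\mathbb B(x,\kappa\varphi(x))$. If two such balls meet, their intersection is convex and contains an open subset of $\mathbb R^k$, so the extensions agree. The balls cover $\Lambda(0,L-D-5)$. Cauchy's estimates now give (d). ∎

**Lemma 2.2.** *Let the origin have type $k$, with axis $\mathbb R^k\times\{0\}$, and fix $L$. For small $\ell$, the slice $M_{-\ell^2}$ is an $\ell$-tube over $B(0,L\ell)$ with $c(0)=o(\ell)$. Its state extends holomorphically to $\mathbb B(0,L\ell)$ and tends to zero uniformly there as $\ell\to0$.*

*Proof.* Rescale so that time $-\ell^2$ becomes $-\lambda^{-2}$. By (E2), the function $v=h-\sqrt{-2mt}$ tends to zero in $C^\infty_{\rm loc}(\mathbb R^k\times S\times I)$. It solves the equation in (2.5) with $p=0$.

Fix $\varphi$ and $\chi$ as above, on a ball so large that $\kappa\varphi(0)\ge4L$. Repeat the argument with $\Theta_\zeta(x,t)=x+(t+1)\varphi(x)\zeta$. Now $\pi=\pi'=0$, and the data $g,V_0$ are independent of $\zeta$ and tend to zero with $\ell$. Equation (2.7) acquires the linear term $\varphi\,\zeta\cdot\partial^aV$.

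A first-order term with smooth bounded coefficients does not affect Schauder solvability. So the linearization at $V=0$ has an inverse bounded by $C(\varphi)$, uniformly for $|\zeta|\le\kappa$. For small $\ell$, the contraction principle gives a solution that is holomorphic in $\zeta\in\mathbb B(0,\kappa)$ and tends to zero with $\ell$. Thus $v|_{t=-\lambda^{-2}}$ extends to $\mathbb B(0,2L)$ and tends to zero there. Cauchy's estimates give the claim. ∎

### 2.3 The one-step map

In Lemma 2.1, let $U^+$ be the state of the new $\lambda^{-1}$-tube, and put $Y=(\partial v,\partial^2v,\partial p)$. For fixed $x$, regard (2.5) as an equation on $S\times I$ with independent parameters $U$ and $Y$. The implicit function theorem gives a holomorphic map $\Psi$ into $Z$, defined near $0$, with $\Psi(0)=0$ and
$$v(x)=\Psi(U(x),Y(x)).\tag{2.8}$$

Let $\Pi(v)\cdot\omega$ be the first harmonic of $v|_{t=-\lambda^{-2}}$. Then
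$$p^+=p+\Pi(\partial v),\qquad u(U^+)=\lambda\big(v|_{t=-\lambda^{-2}}-\Pi(v)\cdot\omega\big).$$
The map $U\mapsto(u(U),p)$ is a local biholomorphism onto a neighborhood of $0$ in $(\mathbb C\oplus\mathcal W)\times(\mathbb C^{m+1})^k$. Hence $U^+=\Phi(U,Y)$ for a fixed holomorphic map $\Phi$.

The exact solutions (2.3) give $\Phi((f,0,p),0)=(\lambda^2f,0,p)$, first for real and then for complex $f,p$. By (2.6), the derivative of $\Phi$ in $w$ at $0$ is $(0,T,0)$. Therefore
$$U^+=(\lambda^2f,\,Tw,\,p)+B_1(U)w+B_2(U,Y)Y.\tag{2.9}$$
Here $B_1,B_2$ are holomorphic operator-valued maps, $B_1(0)=0$, and $B_1$ has no $p$-component.

Fix $\varepsilon_0$ so small that (2.8) and (2.9) hold, and $|U^+|\le1$, on $\Lambda(0,L-2D)$. Then fix $D\ge100n\lambda$ and $\varepsilon_1\le\varepsilon_0$ as in Lemma 2.1.

We will iterate Lemma 2.1 at scales $\ell_i=\lambda^{-i}\ell_0$ and times $t_i=-\ell_i^2$. The cores and states are denoted $c_i$ and $U_i=(f_i,w_i,p_i)$, as functions of the unrescaled variable $x$. We record three consequences of the lemma.

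*Consistency.* The new cross-section over $x$ is the part of the flow over $x$ within distance $D\ell_i/2$ of $c_i(x)$. So tubes descending from the same tube agree wherever both are defined, and so do their holomorphic extensions.

*Trapping.* Suppose the lemma is applied at indices $j,\dots,i$, and $x$ lies in the base of $\Omega$ each time. If $(x,y)\in M_t$, $|t|\le\ell_i^2$ and $|y-c_j(x)|\le D\ell_j/2$, then induction using (a) and (c) gives
$$|y-c_i(x)|\le10n\ell_i,\qquad|y-c_{i+1}(x)|\le D\ell_{i+1}/2.\tag{2.10}$$

*Limits.* Suppose a self-shrinker is a limit of tubes as in Lemma 2.1, over balls exhausting $\mathbb R^k$. Then it is a round $\mathbb R^k\times S^m$ of multiplicity one, by (E3).

## 3. A monotonicity inequality

### 3.1 Weighted Taylor norms

Let $g$ be a holomorphic germ at $x_0$ with values in a Banach space. Write $g(x_0+z)=\sum g^{(d)}(z)$, where $g^{(d)}$ is homogeneous of degree $d$. Let $|g^{(d)}|$ be its supremum on the complex unit ball. For $K=16/\kappa^2$ and an integer $N\ge1$, define
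$$\|g\|_R=\sum_{d\ge0}|g^{(d)}|\,R^dK^{-(d-N)_+}.$$
We write $\|g\|_R'$ for the same sum without the term $d=0$, and $[g]_R$ for the full sum with $N=\infty$. The norm increases with $N$, and
$$\sup_{\mathbb B(x_0,R/K)}|g|\le\|g\|_R\le[g]_R,\qquad\|g\|'_{sR}\le s\|g\|'_R\quad(0<s\le1).$$

The weights are submultiplicative in $d$, so bounded multilinear maps act on these spaces with the same bounds. Let $F$ be a holomorphic map between Banach spaces, defined near $0$. Expanding $F$ in its Taylor series, we get
$$\|F(g)-F(0)\|_R\le C_F\|g\|_R\quad\text{if }\|g\|_R\le1/C_F.\tag{3.1}$$
The constant does not depend on $N$ or $R$.

Suppose next that $|g|\le1$ on $\mathbb B(x_0,\kappa R/2)$ and $\kappa R/4\le\rho\le R$. For $d>2N$, the $d$-th term of $\|g\|_\rho$ is at most $(2/\kappa)^dK^{-d/2}=2^{-d}$. In particular, $\|g\|_\rho$ is finite and continuous in $\rho$. Cauchy's estimate gives $|\partial_ig^{(d)}|\le3d\,|g^{(d)}|$. Splitting the sum at $d=2N$, we obtain
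$$\|\partial g\|_\rho\le\frac CR\big(N\|g\|_\rho+1\big).\tag{3.2}$$

**Lemma 3.1.** *There is $C_1$ such that the following holds for all small $\varepsilon$ and all large $C_*$. Let $M_{-\ell^2}$ be an $\ell$-tube over $B(x_0,R)$, with $R\ge C_*N^2\ell$. Suppose $U$ is holomorphic on $\Lambda(x_0,R)$, with $|U|\le6\varepsilon$ there and $\|U\|_R\le6\varepsilon$. Put $\eta=C_1N\ell/R$. Then*
$$\|f^+-\lambda^2f\|_R\le\|w\|_R+\eta,\qquad\|w^+\|_R\le\tfrac12\|w\|_R+\eta,\qquad\|p^+-p\|_R\le\eta.\tag{3.3}$$

*Proof.* Rescale to $\ell=1$. By Lemma 2.1(d), the functions $v$, $\partial v$ and $p$ are bounded by 1 on $\mathbb B(x_0,\kappa R/2)$. In particular $\|v\|_{\kappa R/4}\le2$.

Suppose $\|v\|_\rho\le3$ for some $\rho\in[\kappa R/4,R]$. Applying (3.2) to $v$, $\partial v$ and $p$ gives $\|Y\|_\rho\le CN/R$. Then (2.8) and (3.1) give $\|v\|_\rho\le C(\varepsilon+N/R)\le1$. By continuity in $\rho$, we conclude that $\|v\|_R\le1$ and $\|Y\|_R\le CN/R$.

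By (3.1), we have $\|B_1(U)\|_R\le C\varepsilon\le1/4$ and $\|B_2(U,Y)\|_R\le C$. Now (3.3) follows from (2.9). ∎

Fix such an $\varepsilon$, with $6\varepsilon\le\varepsilon_1$ and $\varepsilon\le1/(10\lambda^2)$. The next lemma recovers a bound on the lens from the weighted norm. Put
$$a_0=\frac{\log2}{|\log(1-\kappa/4)|},\qquad\beta=\frac1{2a_0},\qquad\delta=N^{-\beta}.$$

**Lemma 3.2.** *There is $N_0$ such that the following holds for $N\ge N_0$. Suppose $g$ is holomorphic with $|g|\le1$ on $\Lambda(x_0,(1-\delta/2)R)$, and $\|g\|_R\le1$. Then*
$$\sup_{\Lambda(x_0,R')}|g|\le\|g\|_{R'}+\varepsilon/2\qquad\text{for all }R'\le(1-\delta)R.$$

*Proof.* First let $F$ be holomorphic on $\Lambda(0,1)$, with $|F|\le1$, and suppose $F$ vanishes to order $N$ at $0$. We claim that, for $0<\theta<1$,
$$|F|\le4^{-N\theta^{a_0}}\quad\text{on }\Lambda(0,1-\theta).$$
Given $z\in\Lambda(0,1)$, put $r_i=\kappa(1-\kappa/4)^i$ and $z_i=(1-r_i/\kappa)z$. By convexity, $\mathbb B(z_i,r_i)\subset\Lambda(0,1)$. Also $\mathbb B(z_{i+1},r_{i+1}/4)\subset\mathbb B(z_i,r_i/2)$.

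The Schwarz lemma gives $|F|\le4^{-N}$ on $\mathbb B(z_0,r_0/4)$. Hadamard's three-circles theorem then gives, inductively, $|F|\le4^{-N2^{-i}}$ on $\mathbb B(z_i,r_i/4)$. Take the largest $i$ with $(1-\kappa/4)^i\ge\theta$. This ball contains $(1-\theta)z$, and $2^{-i}\ge\theta^{a_0}$. The claim follows.

Now let $Q$ be the Taylor polynomial of $g$ of degree $N$. Then $|Q|\le\|g\|_\rho$ on $\Lambda(x_0,\rho)$ for every $\rho\le R$. Apply the claim to $(g-Q)/2$ on $\Lambda(x_0,(1-\delta/2)R)$, with $\theta=\delta/2$. This gives $|g-Q|\le2\cdot4^{-2^{-a_0}\sqrt N}$ on $\Lambda(x_0,(1-\delta)R)$, which is at most $\varepsilon/2$ for large $N$. ∎

Enlarge $N_0$ so that $\delta_0=N_0^{-\beta}\le1/5$. Put $\sigma=\delta_0\varepsilon/100$, and fix $C_*\ge\max(4D,2C_1/\sigma)$ as in Lemma 3.1. From now on $N\ge N_0$.

### 3.2 Runs

A radius $R$ is *good* at the center $x_0$ and index $i$, for the parameter $N$, if:

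- **(G1)** $M_{t_i}$ is an $\ell_i$-tube over $B(x_0,R)$, and $U_i$ is holomorphic on $\Lambda(x_0,R)$ with $|U_i|\le6\varepsilon$.
- **(G2)** $\|f_i\|'_R\le\varepsilon$, $\|p_i\|'_R\le\varepsilon$ and $\|w_i\|_R\le\sigma$.
- **(G3)** $|f_i(x_0)|\le\varepsilon$ and $|p_i(x_0)|\le\varepsilon$.
- **(G4)** $R\ge C_*N^2\ell_i$.

If $R_i$ is good at index $i$, then Lemma 3.1 applies, and we define
$$R_{i+1}=\max\{\rho\le(1-\delta)R_i:\ \|f_{i+1}\|'_\rho\le\varepsilon\}.$$
Starting from a good radius, we repeat this as long as the radii are good, keeping $x_0$ and $N$ fixed. We call the resulting sequence a *run*. Along a run put
$$L_i=\frac{R_i}{\ell_i},\qquad s_i=\frac{R_{i+1}}{R_i},\qquad\eta_i=\frac{C_1N}{L_i},\qquad e_i=\|w_i\|_{R_i}+\eta_i.$$
At a good index, $\eta_i\le\sigma/(2N)$ and $e_i\le2\sigma$.

The letter $q$ will always denote an integer with $1\le q\le1/\delta$. In particular $q\le N$. Define
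$$A_q(i)=\sum_{d=1}^q|f_i^{(d)}|\,R_i^d\in[0,\varepsilon].$$
We say that a *$q$-drop* occurs at $i$ if $s_i^q\le1/(4\lambda^2)$.

**Lemma 3.3.** *Suppose $R_i$ is good.*

*(a) We have $s_i\ge1/(2\lambda^2)$, and (G2) holds at $i+1$. If (G3) holds at $i+1$, then so does (G1), and moreover*
$$\|f_i\|_{R_{i+1}}\le\varepsilon/4,\qquad|f_i|\le\varepsilon\ \text{ on }\Lambda(x_0,R_{i+1}).\tag{3.4}$$

*(b) For every $q$,*
$$A_q(i+1)\ge A_q(i)+\frac\delta2\min\{A_q(i),\,\varepsilon-A_q(i)\}-e_i.\tag{3.5}$$

*(c) If a $q$-drop occurs at $i$, then $A_q(i+1)\ge2\varepsilon/3$. If $A_q(i)\ge\varepsilon/2$, then $s_i^q\le3/\lambda^2$.*

*Proof.* (a) By (3.3), $\|f_{i+1}\|'_{R_i}\le2\lambda^2\varepsilon$, which gives the bound on $s_i$. Also $\|w_{i+1}\|_{R_i}\le\sigma$. Since $\eta_i\le\delta\varepsilon$, we have $\|p_{i+1}\|'_{R_{i+1}}\le(1-\delta)(\varepsilon+\eta_i)\le\varepsilon$. This proves (G2).

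Assume (G3) at $i+1$. Then $\|U_{i+1}\|_{R_{i+1}}\le5\varepsilon$, and $\|U_{i+1}\|_{R_i}\le1$ by (3.3). Moreover $|U_{i+1}|\le1$ on $\Lambda(x_0,R_i-2D\ell_i)$, and $2D\ell_i\le\delta R_i/2$. Lemma 3.2 gives (G1). Finally, $\|f_i\|_{R_{i+1}}\le\lambda^{-2}(2\varepsilon+e_i)\le\varepsilon/4$. Lemma 3.2 applied to $f_i$ completes (3.4).

(b) Put $g=\lambda^2s_i^q$. The terms of degree at most $q$ in (3.3) give
$$A_q(i+1)\ge gA_q(i)-e_i.\tag{3.6}$$
This proves (3.5) if $g\ge1+\delta/2$.

Suppose $g<1+\delta/2$. Since $(1-\delta)^q\ge1/4$, this forces $s_i<1-\delta$. Hence $\|f_{i+1}\|'_{R_{i+1}}=\varepsilon$. The terms of degree greater than $q$ in (3.3) then give
$$\varepsilon-A_q(i+1)\le s_ig\,(\varepsilon-A_q(i))+e_i.\tag{3.7}$$
Since $s_ig\le1-\delta/2$, we again obtain (3.5).

(c) The first claim follows from (3.7) with $g\le1/4$. The second follows from (3.6) and $A_q(i+1)\le\varepsilon$. ∎

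We will use (3.5) in two ways.

**(P1)** If $N=N_0$, then $e_i\le\delta\varepsilon/4$. So $A_q(i)\ge\varepsilon/2$ implies $A_q(i+1)\ge\varepsilon/2$.

**(P2)** Suppose a run is good, with $L_i\ge2^{i-j}C_*N^2$, on an interval of indices starting at $j$. On that interval $\sum\eta_i\le\sigma$, and (3.3) gives $\sum e_i\le5\sigma$. So after a $q$-drop we have $A_q\ge\varepsilon/2$ on the rest of the interval.

## 4. Finite and infinite order

Let the origin be as in Theorem C, and let $\ell_i=\lambda^{-i}$. Call a run *central* if $x_0=0$ and its first tube satisfies $|c_j(0)|\le D\ell_j/2$. By (2.10) applied to the origin, all its tubes satisfy the corresponding bound. By (E2), for large $i$ these tubes agree near $x=0$ with those of Lemma 2.2.

Hence $U_i(0)\to0$. Moreover, there are $j_*$ and numbers $L_i^*\to\infty$, independent of the run and of $N$, such that
$$[U_i]_{L_i^*\ell_i}\le\varepsilon\quad\text{and}\quad L_i^*\ge C_*N_0^2\qquad\text{for }i\ge j_*.$$
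We consider only central runs starting at indices $j\ge j_*$. For them (G3) always holds, and
$$L_{i+1}\ge\min\{\lambda(1-\delta)L_i,\ L^*_{i+1}\}.\tag{4.1}$$
So a central run can end only by violating (G4), and it never ends if $N=N_0$.

Along an infinite central run, (4.1) gives $L_i\to\infty$, so $\eta_i\to0$. By (3.3), $\|w_i\|_{R_i}\to0$ and $e_i\to0$. Since $\|p_{i+1}\|'_{R_{i+1}}\le(1-\delta)(\|p_i\|'_{R_i}+\eta_i)$, also $\|p_i\|_{R_i}\to0$.

It follows that each $A_q(i)$ tends to $0$ or to $\varepsilon$. Indeed, fix a small $a>0$ and take $i$ so large that $e_i\le\delta a/4$ from then on. By (3.5), $A_q$ increases by at least $\delta a/4$ at each step while it lies in $[a,\varepsilon-a]$. Once above $\varepsilon-a$, it stays there.

**Definition.** The origin has *finite order* if $A_q(i)\to\varepsilon$ for some infinite central run, with some parameter $N$, and some $q$. Otherwise it has *infinite order*.

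**Proposition 4.1.** *Suppose the origin has finite order, and take a run as in the definition. There are $d\ge2$ and real homogeneous polynomials $P_i$ of degree $d$ such that $|P_i|\to\varepsilon$, $P_{i+1}-P_i\to0$, and*
$$U_i(R_iz)-(P_i(z),0,0)\to0\quad\text{uniformly on }\mathbb B(0,1/K).\tag{4.2}$$
*Moreover, (II)(a) and the last sentence of Theorem C hold. Every limit of the $P_i$ is a positive multiple of an element of $\mathcal P$.*

*Proof.* Let $d$ be the least $q$ with $A_q\to\varepsilon$, and put $P_i(z)=f_i^{(d)}(R_iz)$. Then $|P_i|\to\varepsilon$. Since $\|f_i\|'_{R_i}\le\varepsilon$, the remaining terms tend to zero in norm. This gives (4.2).

By (3.3), $|P_{i+1}-\lambda^2s_i^dP_i|\le e_i$. Hence $\lambda^2s_i^d\to1$ and $P_{i+1}-P_i\to0$. It follows that $L_{i+1}/L_i\to\lambda^{1-2/d}$. As $L_i\to\infty$, we get $d\ge2$.

At step $i$, Cauchy's estimates show that $Y\to0$ uniformly over $B(0,R_i/2)$. So by (2.8) and (2.3), for $t\in[t_i,t_{i+1})$ and $|x|\le R_i/(2K)$, the cross-section over $x$ is $o(\ell_i)$-close to a round sphere of radius
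$$\sqrt{2m\big(\ell_i^2P_i(x/R_i)-t\big)}.$$
Take $R(t)=R_i/(2K)$, and let $\mathcal P$ be the set of limits of the polynomials $\ell_i^2|t|^{-1}P_i(\,\cdot/(2K))$. This proves (II)(a).

If $d\ge3$, then $L_i$ grows geometrically, so $\sum e_i<\infty$. The polynomials $F_i=\ell_i^2f_i^{(d)}$ satisfy $|F_{i+1}-F_i|\le(e_i/\varepsilon)|F_i|$ for large $i$. They therefore converge to some $F\ne0$, and $R_i^d/\ell_i^2\to\varepsilon/|F|$. In this case we can instead take $R(t)=r_0|t|^{1/d}$ and $\mathcal P=\{r_0^dF\}$, for a small $r_0>0$. ∎

**Proposition 4.2.** *If the origin has infinite order, then every central run is infinite and has no $q$-drop, for any $q$.*

*Proof.* Suppose a 5-drop occurs at $i$. Then $A_5(i+1)\ge2\varepsilon/3$. Since $s_i<1-\delta$, inequality (4.1) gives $L_{i+1}\ge C_*N_0^2$. Lowering $N$ to $N_0$ decreases the norms and does not change $A_5$. So $R_{i+1}$ is good for the parameter $N_0$. The run with that parameter starting from $R_{i+1}$ is infinite, and it has $A_5\ge\varepsilon/2$ by (P1). This contradicts infinite order.

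Thus $L_{i+1}/L_i\ge\lambda(4\lambda^2)^{-1/5}\ge2$ at every step. So the run is infinite and (P2) applies. A $q$-drop would give $A_q\ge\varepsilon/2$ forever, which again contradicts infinite order. ∎

## 5. Infinite order implies alternative (I)

Assume the origin has infinite order. Along one run the radii tend to zero, because each step loses a factor $1-\delta$. We will restart the runs at each step with a larger $N$, so that the losses become summable.

Given $R$, put $r(x)=\kappa(R-|x|)$. Let $H(j,R,\mu)$ be the following statement:

> $M_{t_j}$ is an $\ell_j$-tube over $B(0,R)$ with $|c_j(0)|\le D\ell_j/2$. Its state is holomorphic on $\Lambda(0,R)$. For every center $x\in B(0,R)$,
> $$[f_j]_{r(x)}\le\varepsilon,\qquad[w_j]_{r(x)}\le\sigma,\qquad[p_j]_{r(x)}\le\mu.$$

**Proposition 5.1.** *There are $\gamma>0$ and $\bar L$ such that, if $j\ge j_*$, $L=R/\ell_j\ge\bar L$ and $\mu\le\varepsilon/2$, then*
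$$H(j,R,\mu)\ \Longrightarrow\ H\big(j+1,\,(1-L^{-\gamma})R,\ \mu+\sigma L^{-1/4}\big).$$

*Proof.* Take $N=\lceil L^{1/4}\rceil$ and $\theta=L^{-\gamma}$, where $\gamma\le1/8$ is chosen below. For $|x|\le(1-\theta)R$ and large $\bar L$,
$$r(x)/\ell_j\ge\kappa L^{7/8}\ge128\kappa^{-1}C_*N^2.\tag{5.1}$$
So $r(x)$ is good at the center $x$ and index $j$. Let $R_i(x)$ be the resulting run.

For an integer $1\le J\le1/\delta$, call $x$ *$J$-stable* if this run is good at $j,\dots,j+J$ and $s_i\ge\exp(-1/(2J))$ for $j\le i<j+J$. Put $\Gamma=\log(4\lambda^2)$. The absence of a $q$-drop means $s_i>\exp(-\Gamma/q)$. By Proposition 4.2 with $q=\lfloor1/\delta\rfloor$, the point $0$ is $J$-stable for some $J\ge cN^\beta$.

**Step 1: stability passes to neighbors.** *There are constants $b_0\in(0,1)$ and $J_*\ge8$ with the following property. Let $x,x'$ have norm at most $(1-\theta)R$, with $|x'-x|\le r(x)/4$. If $x$ is $J$-stable and $J\ge J_*$, then $x'$ is $J'$-stable for some $J'\ge b_0J$.*

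Put $r'=r(x')$, so that $r'\le2r(x)$, and put $\rho=\kappa r'/32$. For $j\le i<j+J$ we have $R_{i+1}(x)\ge r(x)/2$. By (3.4), $|f_i|\le\varepsilon$ on $\Lambda(x,r(x)/2)$, which contains $\mathbb B(x',\kappa r'/8)$. Cauchy's estimates at the center $x'$ give
$$|f_i(x')|\le\varepsilon,\qquad\|f_i\|'_\rho\le\varepsilon/3\qquad(j\le i<j+J).\tag{5.2}$$

We claim that the run at $x'$ is good for $j\le i<j+J$, and argue by induction. By (5.2), $R_{i+1}(x')\ge\min\{(1-\delta)R_i(x'),\rho\}$ as long as $i+1<j+J$. Hence $R_i(x')\ge(1-\delta)^J\rho\ge\rho/4$. With (5.1), this gives $L_i\ge2^{i-j}C_*N^2$. So (G4) holds and (P2) applies. Then $|p_i(x')|\le\mu+\sigma\le\varepsilon$, which together with (5.2) gives (G3). The claim follows from Lemma 3.3(a).

Let $q=\lfloor J/(4\log_2(32/\kappa))\rfloor$. Suppose the run at $x'$ has a $q$-drop at an index $i_0\le j+J/2$. By (P2), $A_q(i)\ge\varepsilon/2$ for $i_0<i<j+J$. By Lemma 3.3(c), $s_i\le2^{-1/q}$ for those $i$. There are at least $J/4$ steps from $i_0+1$ to $j+J-1$, so
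$$R_{j+J-1}(x')\le2^{-J/(4q)}r'\le\rho.$$
Then (5.2) gives $A_q(j+J-1)\le\varepsilon/3$, a contradiction. Hence $x'$ is $\lfloor q/(2\Gamma)\rfloor$-stable. This proves Step 1.

**Step 2: a chain to the edge.** Let $|x|\le(1-\theta)R$. Walk from $0$ to $x$ along the segment, through the points $x_l$ with $R-|x_l|=(1-\kappa/4)^lR$. Each step has length at most $r(x_l)/4$, and there are at most $1+4\kappa^{-1}\log(1/\theta)$ steps. Put
$$a_1=4\kappa^{-1}\log(1/b_0),\qquad\gamma=\min\Big\{\frac18,\frac\beta{4(a_1+2)}\Big\}.$$
For large $\bar L$, repeated use of Step 1 shows that every point of the chain is $J$-stable for some
$$J\ge cN^\beta\theta^{a_1}\ge cL^{2\gamma}\ge\max\{J_*,1/\theta\}.$$
In particular the run at $x$ is good at $j+1$ and $j+2$, and $R_{j+2}(x)\ge(1-\theta)r(x)$.

**Step 3: the new bounds.** Put $R^+=(1-\theta)R$. For $|x|<R^+$ let $r^+=\kappa(R^+-|x|)$, so that $r^+\le(1-\theta)r(x)$. By Step 2, (3.3) and (3.4), the weighted norms at the center $x$ satisfy
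$$\|f_{j+1}\|_{r^+}\le\frac\varepsilon4,\qquad\|w_{j+1}\|_{r^+}\le\frac\sigma2+\frac\sigma{2N},\qquad\|p_{j+1}\|_{r^+}\le\mu+\frac\sigma{2N}.$$
Now apply Lemma 2.1 to the whole tube over $B(0,R)$. The new state satisfies $|U_{j+1}|\le1$ on $\Lambda(0,(1-\theta/2)R)$, which contains $\mathbb B(x,(1+\theta/2)r^+)$. So the terms of degree greater than $N$ contribute at most
$$\sum_{d>N}(1+\theta/2)^{-d}\le\frac\sigma{2N}$$
to each norm $[\,\cdot\,]_{r^+}$. Here we used that $N\theta\ge L^{1/8}$ and $\bar L$ is large. This gives the three required bounds. The bound on $c_{j+1}(0)$ follows from (2.10). ∎

*Proof of (I).* Fix a large $L$. By Lemma 2.2, $H(j_0,L\ell_{j_0},\varepsilon/4)$ holds for some $j_0\ge j_*$. Apply Proposition 5.1 repeatedly. The ratio $R/\ell_j$ at least doubles at each step. So the increments of $\mu$ sum to less than $\varepsilon/4$, and the radii decrease to a limit $R_\infty>0$.

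The cores $c_j$ extend holomorphically to $\mathbb B(0,\kappa R_\infty)$, because their derivatives $p_j$ do, and $|\partial c_j|\le\varepsilon$ there. At real points $|c_{j+1}-c_j|\le\ell_j$. By Montel's theorem, the $c_j$ converge to a real-analytic map $c_\infty$ on $B(0,\kappa R_\infty)$.

By (2.10) and Lemma 2.1(b), in a fixed neighborhood of the origin the flow consists for $t<0$ only of the smooth tube just constructed. At $t=0$ it consists of the graph of $c_\infty$. At each point of this graph, a tangent flow along the scales $\ell_j$ is a limit of tubes. So the point has type $k$, by §2.3.

Finally, the area of the flow in a fixed small ball tends to zero as $t\nearrow0$. The integral of $(\rho^2-|x|^2-|y|^2-2nt)_+^4$ is nonincreasing along a Brakke flow. Taking $\rho$ small, we see that the flow is empty near the origin for $t>0$. ∎

## 6. Finite order implies alternative (II)

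Assume the origin has finite order, and take the run of Proposition 4.1. It remains to prove (II)(b).

Let $X_\nu=(x_\nu,y_\nu,\tau_\nu)\ne0$ be singular points converging to the origin. Let $i=i(\nu)$ be the largest index with
$$|x_\nu|\le R_i/(2K),\qquad|\tau_\nu|\le\ell_i^2/2.\tag{6.1}$$
For large $\nu$, (2.10) gives $|y_\nu-c_i(x_\nu)|\le10n\ell_i$ at every index satisfying (6.1). If all indices satisfied (6.1), then $X_\nu$ would be the origin. So $i(\nu)$ is finite, and $i(\nu)\to\infty$. Pass to a subsequence along which $x_\nu/R_i\to z$, $P_i\to P$, and $\tau_\nu/\ell_i^2$ converges.

**Proposition 6.1.** *We have $z\ne0$, $|y_\nu|+|\tau_\nu|^{1/2}=o(|x_\nu|)$, and $\partial P(z)=0$.*

*Proof.* **Step 1: the location of $X_\nu$.** Rescale by $1/\ell_i$ about $(x_\nu,c_i(x_\nu),0)$ and pass to a limit flow. By (4.2) and $L_i\to\infty$, its slice at time $-1$ in $\{|y|<D\}$ is a round cylinder of radius $\sqrt{2m(1+P(z))}$. By Lemma 2.1(a), this part stays separated from the rest of the flow until time 1. It is therefore the shrinking cylinder, which is singular only at time $P(z)$.

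The rescaled points $X_\nu$ subconverge to a singular point of this part. Hence
$$\tau_\nu/\ell_i^2\to P(z).\tag{6.2}$$
Since $|P(z)|\le\varepsilon<\lambda^{-2}/2$, the second condition in (6.1) also holds at $i+1$. So the first one fails there, and $z\ne0$. Thus $|\tau_\nu|^{1/2}\le\ell_i=o(|x_\nu|)$. Since $|c_i(0)|\le10n\ell_i$ and $p_i\to0$ by (4.2), we also get $|y_\nu|=o(|x_\nu|)$.

**Step 2: a run centered at $X_\nu$.** Suppose $\partial P(z)\ne0$. Take $\tau_\nu$ as the new zero of time, and use the scales
$$\tilde\ell_l=\lambda^{-l}(\ell_i^2+\tau_\nu)^{1/2},\qquad l\ge0.$$
By Lemma 2.1(c), $M_{t_i}$ is also an $\tilde\ell_0$-tube. By (2.4), its state as such is
$$\tilde U_0=\Big(\frac{\ell_i^2f_i-\tau_\nu}{\tilde\ell_0^{\,2}},\ \frac{\ell_i}{\tilde\ell_0}w_i,\ p_i\Big).$$
By (4.2) and (6.2), uniformly for small complex $\zeta$,
$$\tilde U_0(x_\nu+R_i\zeta)\to(F(\zeta),0,0),\qquad F(\zeta)=\frac{P(z+\zeta)-P(z)}{1+P(z)}.$$
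Choose a small $\rho>0$ with $|F|\le\varepsilon/4$ on $\mathbb B(0,2\rho)$. For large $\nu$, the radius $\rho R_i$ is good at the center $x_\nu$ and index $0$, with $N=N_0$. We mark the quantities of this run with tildes. Let $l_\nu\le\infty$ be its last good index.

Fix $l$ and let $\nu\to\infty$. By induction on $l$, Lemma 3.3(a) and (3.3) give $\tilde L_l\to\infty$, $\tilde e_l\to0$ and $\tilde U_l(x_\nu)\to0$. Hence $l_\nu\to\infty$.

Since $\partial F(0)\ne0$, the number $\tilde A_1(0)$ has a positive limit. By (3.5), there is a fixed $l_*$ with $\tilde A_1(l_*)\ge\varepsilon/2$ for large $\nu$. Then (P1) and Lemma 3.3(c) give
$$\tilde A_1(l+1)\ge\varepsilon/2,\qquad\tilde L_{l+1}\le\tilde L_l/2\qquad(l_*\le l\le l_\nu).\tag{6.3}$$
In particular $l_\nu$ is finite, and $\sum_{l\le l_\nu}\tilde\eta_l\le\sigma+o(1)$. So $|\tilde p_{l_\nu+1}(x_\nu)|\le\varepsilon$. As the index $l_\nu+1$ is not good, we must have
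$$|\tilde f_{l_\nu+1}(x_\nu)|>\varepsilon\qquad\text{or}\qquad\tilde L_{l_\nu+1}<C_*N_0^2.\tag{6.4}$$

**Step 3: an ancient limit.** Rescale by $1/\tilde\ell_{l_\nu}$ about $X_\nu$ and pass to an ancient limit flow $\mathcal N$. The origin is a singular point of $\mathcal N$.

Let $a\geq0$ be an integer. By (6.3), $\tilde L_{l_\nu-a}\ge2^a$ for large $\nu$. So the slice $\lambda^{-a}\mathcal N_{-\lambda^{2a}}$ is a 1-tube over $B(0,2^a)$, with state bounded by $6\varepsilon$ on $\Lambda(0,2^a)$. By (2.10), its core passes within $10n$ of the origin. The slice contains nothing else over this ball, by (2.10) applied from index $0$ and the fact that $\tilde\ell_0/\tilde\ell_{l_\nu}\to\infty$. By §2.3 and (E2), the tangent flow of $\mathcal N$ at $-\infty$ is a multiplicity-one $\mathbb R^k\times S^m$. So (E4) applies.

On bounded parts of these slices, Cauchy's estimates give $|h_{ij}|\le C2^{-a}$. By (2.1), each tangent space there has a $k$-dimensional subspace on which $|\mathrm{II}|\le C2^{-a}$. Inward quadratic bending would give an $(m+1)$-dimensional subspace on which $\mathrm{II}\ge c/a$, spanned by the sphere directions and one bending direction. Since $k+m+1>n$, the two subspaces would meet nontrivially. This is impossible for large $a$.

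The flow $\mathbb R^{k-1}\times$bowl has no singular points. Thus $\mathcal N$ is a round shrinking cylinder that becomes extinct at time $0$.

The convergence to $\mathcal N$ is therefore smooth at negative times. By (2.3),
$$\tilde f_{l_\nu+1}(x_\nu)\to0,\qquad\tilde\ell_{l_\nu+1}\,\partial\tilde f_{l_\nu+1}(x_\nu)\to0.$$
The first limit and (6.4) show that $\tilde L_{l_\nu+1}$ is bounded. The second then gives $\tilde A_1(l_\nu+1)\to0$, contradicting (6.3). Hence $\partial P(z)=0$. ∎

*Proof of (II)(b).* Suppose the parabolic dilations of $\mathcal S$ by $1/r_\nu\to\infty$ converge. Choose $j_\nu$ with $R_{j_\nu+1}<r_\nu\le R_{j_\nu}$, and pass to a subsequence with $P_{j_\nu}\to P$.

A nonzero point of the limit set comes from singular points $X_\nu$ whose parabolic distance from the origin is comparable to $r_\nu$. By Proposition 6.1, $|x_\nu|$ is comparable to both $r_\nu$ and $R_{i(\nu)}$. Since $s_i\le1-\delta$, the difference $i(\nu)-j_\nu$ is bounded. As $P_{i+1}-P_i\to0$, we get $P_{i(\nu)}\to P$. By Proposition 6.1 and homogeneity, the limit point has the form $(x,0,0)$ with $\partial P(x)=0$. ∎

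In case (I) the blowup of $\mathcal S$ is a $k$-plane, so (I) and (II) exclude each other. This completes the proof of Theorem C.

## 7. Proofs of Theorems A, B and D

*Proof of Theorem A.* For $k=1$, a nonzero homogeneous polynomial has no critical point other than $0$. So in case (II) every blowup of $\mathcal S$ is a single point. If singular points accumulated at the origin, dilating by the inverses of their distances would produce a blowup containing a point at distance 1. Hence the singularity is isolated. Case (I) is the other alternative of the theorem. ∎

*Proof of Theorem B.* The set $\mathcal S$ is compact, and spherical singularities are isolated [Hu84]. By Theorem A, each point of $\mathcal S$ has a neighborhood in $\mathcal S$ that is a point or an analytic arc in one time-slice. So $\mathcal S$ has finitely many components. Each is a point or a closed analytic curve on which time is constant. Just before that time, the local tubes from §5 form a closed component of the flow, which collapses onto the curve. This proves (1).

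At regular and spherical points, the nonempty limit flows are planes and spheres. At a neck singularity $X$ they are planes, spheres, cylinders, bowls or ancient ovals [CHH, CHHW, BL]. Suppose an oval occurred. As observed in [BCHH], the flow would then have small closed convex components converging to $X$. By [Hu84], these would produce spherical singularities converging to $X$. Both alternatives of Theorem C rule this out when $k=1$. This proves (2). ∎

*Proof of Theorem D.* Let $\mathcal F$ be the set of points of type $k$ satisfying (II). Suppose $\mathcal H^s(\mathcal F)>0$ for some $s>k-1$. We use Federer's argument. At some point of $\mathcal F$, the upper density of $\mathcal F$ for the Hausdorff content $\mathcal H^s_\infty$ is positive. This content is upper semicontinuous under Hausdorff convergence of compact sets. So some blowup of $\mathcal S$ at that point has positive $\mathcal H^s$ measure. By (II)(b), this blowup lies in a proper algebraic subset of $\mathbb R^k$, a contradiction.

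For the second statement, let $\mathcal R$ be the set of points of type $n-1$ satisfying (I). It is an analytic $(n-1)$-manifold, it is open in $\mathcal S$, and time is locally constant on it. By Theorem C and the first statement, $\mathcal S\setminus\mathcal R$ has dimension at most $n-2$. It remains to show that $\mathcal R$ is closed.

Suppose $X\in\overline{\mathcal R}\setminus\mathcal R$. By (E5), $X$ has type $n-1$. Near $X$, the points of that type form a Lipschitz graph over a relatively closed subset of a ball in the axis. The part of this graph in $\mathcal R$ lies over an open set $O$, by invariance of domain. The projection of $X$ lies in $\overline O\setminus O$.

Take $x_1\in O$ very close to the projection of $X$. The largest open ball about $x_1$ contained in $O$ has a boundary point $x_2\notin O$. The point of the graph over $x_2$ satisfies (II). But any blowup of $\mathcal S$ at that point contains a Lipschitz graph over a half-space of $\mathbb R^{n-1}$, contradicting (II)(b). So $\mathcal R$ is a compact manifold, and it has finitely many components. ∎
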